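\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\title{Universal bandwidth selection for density and conditional density
estimators: impossibility and the sharp constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how close a data-driven bandwidth can come to the best bandwidth when
nothing is known about smoothness. In $L_2$, cross-validation is asymptotically
optimal for every bounded density. In $L_1$, the classical guarantee for all
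densities is the factor $3$ of Devroye and Lugosi. We first show that for
$p\neq2$ no selector is universally optimal in $L_p$, and that a factor of two
must be lost in $L_1$ and in $L_\infty$. This covers kernel estimators and
boundary adaptive local polynomial conditional density estimators. We then find
the sharp constant in $L_1$. In any dimension and for any nonnegative kernel, no
selector can guarantee a factor below $(3+\sqrt5)/2\approx2.618$ with probability
tending to one. With the Laplace kernel, a new selector guarantees this factor
almost surely for every density. For expected loss with that kernel, the best
factor lies between $2$ and $5/2$.
\end{abstract}

\section{Introduction}

Let $\bz_i=(y_i,\bx_i)$, $1\le i\le n$, be independent draws from a density $f$
on $\R^D$, where $D=1+d$ and $d\ge0$ is the number of covariates. Estimators of
$f$, or of the conditional density $f(y|\bx)$, come in families
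$(\widehat f_h:h>0)$ indexed by a bandwidth. The basic example is
\begin{equation}\label{eq:kde}
\widehat f_h(\bz)=\frac1n\sum_{i=1}^nK_h(\bz-\bz_i),\qquad
K_h(\bz)=h^{-D}K(\bz/h).
\end{equation}
Write $J_n(h)$ for the $L_p$ distance between $\widehat f_h$ and its target. A
\emph{selector} is a measurable, possibly randomized, function $H_n\in(0,\infty)$
of the data. Its quality is measured by the ratio
\[
\rho_n=\frac{J_n(H_n)}{\inf_{h>0}J_n(h)} .
\]

For $p=2$, Stone \cite{Stone} proved that cross-validation gives $\rho_n\to1$
almost surely for every bounded density, with no smoothness condition. Squared
error is often not the loss of interest, however. Cattaneo, Chandak, Jansson and
Ma \cite{CCJM} select the bandwidth of their conditional density estimator by
integrated mean squared error, while their guarantees concern the uniform norm.
When a density is used to compute probabilities, the relevant loss is total
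variation, which is $p=1$. For that loss, Devroye and Lugosi \cite{DL96,DL97}
constructed selectors such that, under conditions on the kernel only,
\begin{equation}\label{eq:DL}
\limsup_{n\to\infty}\frac{\E J_n(H_n)}{\inf_{h>0}\E J_n(h)}\le3
\qquad\text{for every density }f.
\end{equation}
Whether $3$ can be replaced by $1$, and what the right constant is if it cannot,
have to our knowledge remained open since then. See \cite{Dev97,DLbook} for
accounts of the problem.

We give three main results. The first is that Stone's theorem is special to
$L_2$ (Theorem \ref{thm:p}). For every $p\ne2$, each selector loses a factor
$\kappa_p>1$ at some continuous density bounded away from zero on the unit cube,
and $\kappa_1=\kappa_\infty=2$. In particular, the constant in \eqref{eq:DL}
cannot be taken below $2$ for any kernel.

The other two results determine the best constant for $\rho_n$ in total
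variation. Let
\[
\phi=\frac{1+\sqrt5}{2},\qquad \phi^2=1+\phi=2+\frac1\phi\approx2.618 .
\]
No nonnegative kernel admits a selector that keeps $\rho_n$ below a constant
smaller than $\phi^2$ for all densities (Theorem \ref{thm:lower}). With the
Laplace kernel, one selector has $\limsup_n\rho_n\le\phi^2$ almost surely for
all densities (Theorem \ref{thm:upper}). It computes a lower estimate of the loss
at each bandwidth, and takes the largest bandwidth whose estimate is within the
factor $\phi$ of the minimum.

The golden ratio arises as follows. Suppose a large bandwidth incurs a bias $a$
in one region, and a small bandwidth incurs a sampling error $b$ in another.
Structure that is too fine to be seen in the sample can turn the losses of the
two bandwidths into either $(a,\,2a+b)$ or $(a+b,\,b)$. The wrong choice then
costs a factor $2+b/a$ or $1+a/b$, and these agree when $a/b=\phi$. The lower
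bound realizes this dilemma for all bandwidths at once. The upper bound shows
that nothing worse can occur.

Section \ref{sec:main} states these results. Section \ref{sec:app} applies them
to local polynomial estimators, to the criterion \eqref{eq:DL}, and to conditional
densities. The Appendix contains the proofs.

\subsection{Related literature}

Asymptotically optimal $L_1$ bandwidths are known for smooth densities with light
tails \cite{HW,Dev89}. Cross-validation for conditional densities is studied in
\cite{FY,HRL}. Goldenshluger and Lepski \cite{GL} proved $L_p$ oracle inequalities
that give adaptive rates, with leading constants that are not claimed to be sharp.
The selectors behind \eqref{eq:DL} build on the minimum distance method of
Yatracos \cite{Yat}, which is also one ingredient of ours.

Bousquet, Kane and Moran \cite{BKM} showed that the factor $3$ is unavoidable when
one must return one of two arbitrary given densities; see also \cite{MS}. We
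borrow their device of hiding a skewed perturbation at a fine scale. Their bound
does not transfer to bandwidth selection, where the candidates are determined by
the sample, and Theorem \ref{thm:upper} shows that the answer is different. Gluing
finite-sample examples into a single density is a classical technique
\cite{Dev83}.

Taking the largest acceptable bandwidth is in the spirit of Lepski's method
\cite{Lep}. That $L_1$ distances can be estimated below the noise level is known
from \cite{LNS,CL,JHW}; Lemma \ref{lem:poisson} is a qualitative version of this
fact. The constant $\kappa_p$ is the norm of the centering operator on $L_p$,
computed by Franchetti \cite{Fra}.

\subsection{Notation and assumptions}

We write $\|\cdot\|=\|\cdot\|_1$, $g[F]=\int_Fg$, and $R_n(h)=\E J_n(h)$. The
empirical distribution is $\Prob_n$. For $\lambda\ge0$, let
$v(\lambda)=\min(\lambda,\sqrt\lambda)$. Constants denoted by $C$ depend at most
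on $D$, and subscripts show any further dependence.

Let $\mathcal G$ be the set of infinitely differentiable densities on $[0,1]$ with
values in $(1/2,3/2)$. For a density $g$ on $[0,1]$, let $P_g$ be the law under
which $y_i\sim g$ and, independently, $\bx_i$ is uniform on $[0,1]^d$. On the unit
cube, the joint and conditional densities under $P_g$ both equal $g(y)$. In the
next assumption the $L_p$ norm may be taken over the cube, or over $\R^D$ with the
target extended by zero.

\begin{assumption}[Smoother]\label{as:smoother}
$\widehat f_h=T_h(\Prob_n)$ for maps $T_h$ such that, for each $g\in\mathcal G$:
(i) $\|T_h(P_g)-g\|_p\to0$ as $h\to0$; (ii) for each small enough $h$,
$\|T_h(\mu_j)-T_h(P_g)\|_p\to0$ whenever probability measures $\mu_j$ on the cube
converge weakly to $P_g$.
\end{assumption}

For $p<\infty$, the estimator \eqref{eq:kde} satisfies Assumption
\ref{as:smoother} whenever $K\in L_1\cap L_p$ and $\int K=1$, because translation
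is continuous in $L_p$. The total variation results use the following conditions.

\begin{assumption}[Nonnegative kernel]\label{as:K}
$p=1$, and $\widehat f_h$ is \eqref{eq:kde} with $K$ a probability density on
$\R^D$.
\end{assumption}

\begin{assumption}[Laplace kernel]\label{as:L}
Assumption \ref{as:K} holds, and $K$ has characteristic function
$(1+|\xi|_2^2)^{-1}$.
\end{assumption}

For $D=1$ the Laplace kernel is $e^{-|z|}/2$. In general it is the mixture of the
$N(0,2tI_D)$ densities over a standard exponential $t$. It is therefore positive,
radially decreasing, and has an integrable gradient.

\section{Main results}\label{sec:main}

\subsection{Impossibility outside $L_2$}

Let $\kappa_p$ be the supremum of $\|\chi-1\|_p/\|\chi\|_p$ over smooth
$1$-periodic functions $\chi$ with mean one, the norms being taken over $[0,1]$.

\begin{theorem}[Impossibility]\label{thm:p}
Suppose Assumption \ref{as:smoother} holds for some $p\in[1,\infty]$. For every
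selector, at least one of the following holds.
\begin{enumerate}
\item[(i)] For some $g\in\mathcal G$, $J_n(H_n)$ does not tend to zero in
$P_g$-probability, and $\rho_n$ is not bounded in probability.
\item[(ii)] There are a continuous density $g$ with $1/2\le g\le3/2$ and a
sequence $n_j\to\infty$ such that $P_g[\rho_{n_j}\ge c]\to1$ for every
$c<\kappa_p$.
\end{enumerate}
Moreover, $\kappa_p>1$ for all $p\neq2$, and $\kappa_1=\kappa_\infty=2$.
\end{theorem}

A consistent selector must reproduce the local averages of the density that the
sample reveals. In $L_2$, a local average is the best constant approximation. In
any other $L_p$ it need not be, and an oversmoothed estimate can be closer to the
truth for reasons that the data cannot show.

\subsection{A lower bound in total variation}

When the support is unrestricted, regions of low density make the problem harder.
There the sampling error stops growing once the bandwidth falls below the distance
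between observations, which permits the dilemma described in the Introduction.

\begin{theorem}[Lower bound]\label{thm:lower}
Suppose Assumption \ref{as:K} holds, and fix any covariate density $f_\bx$. For
every selector there is a density $g\le1$ on $\R$ such that, under
$f(y,\bx)=g(y)f_\bx(\bx)$,
\[
\limsup_{n\to\infty}\Prob[\rho_n\ge c]\ge\frac12\qquad\text{for every }c<\phi^2 .
\]
\end{theorem}

\subsection{An optimal selector}

The selector has to estimate a loss more accurately than the noise level of the
estimator itself. The following lemma makes this possible.

\begin{lemma}[Estimating a positive part]\label{lem:poisson}
For every $\tau>0$ there is $L_\tau<\infty$ with the following property. For each
$x\ge\tau$ there is an $L_\tau$-Lipschitz function $\psi_x$ on $\{0,1,2,\dots\}$,
measurable in $x$, such that $\psi_x(0)=0$ and
\[
(\lambda-x)_+-\tau v(\lambda)\le\E\psi_x(N)\le(\lambda-x)_+
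\qquad\text{for all }\lambda\ge0,\quad N\sim\mathsf{Poisson}(\lambda).
\]
\end{lemma}

Fix $\eps>0$ with $1/\eps$ an integer. Reserve $m=\lceil\eps^2n\rceil$
observations for validation, and let $u_h$ be the estimator \eqref{eq:kde}
computed from the others. Let $\cH$ consist of the numbers $n^{-2}(1+1/n)^j$ that
lie in $[n^{-2},n]$. For $h,k\in\cH$ we define two lower estimates of $\|u_h-f\|$.
The first is the minimum distance statistic
\[
\mathsf T(h,k)=\int\sigma\,u_h-\frac1m\sum_{\text{validation}}\sigma(\bz_i),
\qquad \sigma=\operatorname{sign}(u_h-u_k).
\]
For the second, partition $\R^D$ into grid cubes $\Delta$ of side $\eps k$. Let
$N$ be Poisson with mean $\mu=m/2$, and let $N_\Delta$ count how many of the first
$\min(N,m)$ validation observations fall in $\Delta$. With $\E_N$ averaging over
$N$ only, put
\[
\mathsf L(h,k)=\frac2\mu\,\E_N\sum_\Delta\psi_{x_\Delta}(N_\Delta),
\qquad x_\Delta=\max\{\tau,\ \mu\,u_h[\Delta]\}.
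\]
The number $\tau$ depends only on $\eps$ and $D$, and is specified in Appendix
\ref{app:compare}. Finally, for $\gamma\ge1$,
\[
\ell(h)=\max_{k\in\cH}\max\{\mathsf T(h,k),\mathsf L(h,k)\},\qquad
\widehat h(\gamma)=\max\Big\{h\in\cH:\ \ell(h)\le\gamma\min_{k\in\cH}\ell(k)\Big\}.
\]
Note that $\ell\ge0$, because $\mathsf T(h,h)=0$. The selected bandwidth is used
with the full sample.

\begin{lemma}[Comparing bandwidths]\label{lem:compare}
Suppose Assumption \ref{as:L} holds, $\eps$ is below a constant depending on $D$,
and $n\ge\eps^{-2}$. Let $h_*$ minimize $\ell$, and put
$\zeta=C_\eps\sqrt{\log(n)/n}$. For every density $f$, with probability at least
$1-n^{-2}$, the following hold for all $h,k\in\cH$:
\begin{enumerate}
\item[(i)] $|J_n(h)-R_n(h)|\le\zeta$ and $\ell(h)\le(1+C\eps)R_n(h)+\zeta$;
\item[(ii)] if $k\le h$, then $R_n(h)\le(1+C\eps)\{R_n(k)+\ell(h)\}+\zeta$;
\item[(iii)] if $h_*\le h<k$, then
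$R_n(h)\le(1+C\eps)\{R_n(k)+\ell(k)+\ell(h_*)\}+\zeta$.
\end{enumerate}
\end{lemma}

The minimum distance argument bounds the excess loss of $h$ over $k$ by
$\ell(h)+\ell(k)$, and this gives the factor $3$. Part (ii) removes one of the two
terms when the competitor is a smaller bandwidth. Part (iii) shows that enlarging
the bandwidth beyond $h_*$ does not worsen the bound against larger competitors.
The choice $\gamma=\phi$ balances the two.

\begin{theorem}[Upper bound]\label{thm:upper}
Suppose Assumption \ref{as:L} holds, and let $H_n=\widehat h(\phi)$. Under the
conditions of Lemma \ref{lem:compare}, for every density $f$,
\begin{equation}\label{eq:oracle}
\Prob\Big[J_n(H_n)\le(\phi^2+C\eps)\min_{h\in\cH}R_n(h)
+C_\eps\sqrt{\log(n)/n}\Big]\ge1-n^{-2}.
\end{equation}
If $\eps=\eps_n\to0$ slowly enough, at a rate that does not depend on $f$, then
\[
\limsup_{n\to\infty}\rho_n\le\phi^2\quad\text{almost surely, for every density }f.
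\]
\end{theorem}

By Theorems \ref{thm:lower} and \ref{thm:upper}, $\phi^2$ is the exact constant for
the Laplace kernel in every dimension, and it is the smallest constant attainable
with any nonnegative kernel.

\section{Applications}\label{sec:app}

\subsection{Local polynomial conditional density estimators}

The estimator of \cite{CCJM} has two steps. A local polynomial regression of
$\I(y_i\le y)$ on $\bx_i$ gives $\widehat F(y|\bx)$. A local polynomial regression
of $\widehat F(y_j|\bx)$ on $y_j$, of order at least one, then gives the density
as its slope. Both steps use the bandwidth $h$ and a symmetric Lipschitz density
on $[-1,1]$ as kernel, in product form for $\bx$. We set the estimate to zero
where a design matrix is singular.

\begin{theorem}[Local polynomial estimators]\label{thm:lp}
This estimator satisfies Assumption \ref{as:smoother} on the unit cube for all
$p\in[1,\infty]$. Hence no selector is asymptotically optimal in $L_p$, $p\neq2$,
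at all continuous densities bounded away from zero. In the uniform norm, every
selector loses a factor of at least $2$.
\end{theorem}

The densities involved are continuous but need not be differentiable. There is
thus no conflict with the bandwidth theory of \cite{CCJM}, which assumes
derivatives.

\subsection{Expected loss}

\begin{theorem}[Expected loss]\label{thm:risk}
Let $p=1$, and let $\widehat f_h$ be \eqref{eq:kde}. For every integrable kernel
with $\int K=1$ and every selector,
\[
\sup_f\ \limsup_{n\to\infty}\frac{\E J_n(H_n)}{\inf_{h>0}R_n(h)}\ \ge\ 2 .
\]
Under Assumption \ref{as:L}, the left side is at most $5/2$ for
$H_n=\widehat h(\gamma)$, where $\eps_n$ is as in Theorem \ref{thm:upper} and
$\gamma$ is drawn uniformly from $[1,2]$, independently of the data.
\end{theorem}

The first part allows signed kernels of any order, and rules out the constant $1$
in \eqref{eq:DL}. The second part shows that randomization helps on average,
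although by Theorem \ref{thm:lower} it cannot help with high probability.

\subsection{Conditional densities in total variation}

Suppose the covariate density $f_\bx$ is known and positive on $\R^d$, and
estimate $f(y|\bx)$ by $\widehat f_h(y,\bx)/f_\bx(\bx)$. The $L_1$ error in $y$,
averaged over $\bx\sim f_\bx$, is then exactly $J_n(h)$. Theorem \ref{thm:lower}
holds for each fixed $f_\bx$. So for every such design, the best factor that can
be guaranteed for all conditional densities is at least $\phi^2$ for nonnegative
kernels, and equals $\phi^2$ for the Laplace kernel.

\section{Conclusion}

Among the $L_p$ losses, only $L_2$ permits universally optimal bandwidth
selection. In total variation, the smallest factor that a nonnegative kernel can
guarantee with probability tending to one is $(3+\sqrt5)/2$. We have not
determined the exact constant for other kernels, such as the Gaussian, or for
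other losses. For expected loss we obtain the interval $[2,5/2]$ rather than a
value. Our selector is designed to attain the constant, and its finite-sample
behavior remains to be studied.

\appendix
\section{Appendix}

\subsection{Proof of Theorem \ref{thm:p}}\label{app:p}

\noindent\textbf{\textit{The constants}}. Clearly $\kappa_p\le2$. For $p=1$, take
$\chi\ge0$ concentrated on a short interval. For $p=\infty$, take $\chi$
proportional to a function with values in $[-1,1]$ that equals $1$ outside a short
interval and reaches $-1$ inside it. In both cases the ratio tends to $2$. For
$1<p<\infty$ with $p\ne2$, smoothing a centered two-valued function with unequal
weights gives a centered $\chi_0$ with
$\int|\chi_0|^{p-1}\operatorname{sign}\chi_0<0$, after a change of sign if
necessary. Then $\|\chi_0+s\|_p<\|\chi_0\|_p$ for small $s>0$, and
$\chi=1+\chi_0/s$ shows that $\kappa_p>1$.

Assumption \ref{as:smoother} gives $\inf_hJ_n(h)\to0$ almost surely for
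$g\in\mathcal G$. So the first statement in (i) implies the second. From now on we
assume that $J_n(H_n)\to0$ in probability for every $g\in\mathcal G$.

\medskip\noindent\textbf{\textit{A random bump}}. Fix a small $\beta>0$, and choose
$\chi$ with ratio above $\kappa_p-\beta$. Let $\xi$ be a smooth function from
$[0,1]$ to $[0,1]$ that vanishes near the endpoints and equals one outside a small
neighborhood of them. For $U$ uniform on $[0,1]$, put
\[
\psi_U=\xi\cdot\{\chi(\cdot+U)-1-c_U\},
\]
where $c_U$ makes $\int\psi_U=0$. Then $\E\psi_U=0$ pointwise. As the neighborhood
shrinks, $c_U\to0$, $\|\psi_U\|_p\to\|\chi-1\|_p$ and
$\|1+\psi_U\|_p\to\|\chi\|_p$, uniformly in $U$. Hence we can fix $\xi$ and numbers
$\mathfrak a$ and $\mathfrak b\ge1$ such that, for all $U$,
\[
\|\psi_U\|_p\ge\mathfrak a,\qquad\|1+\psi_U\|_p\le\mathfrak b,\qquad
\mathfrak a/\mathfrak b\ge\kappa_p-\beta .
\]

\noindent\textbf{\textit{One stage}}. Let $g_0\in\mathcal G$, and let $\alpha>0$ be
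as small as we please. For an integer $j\geq1$, put $w(y)=\cos(2\pi jy)$ and
$\bar g=g_0+\alpha w$. The numbers $\sigma=\alpha\|w\|_p$ and $\eta=\beta\sigma$ do
not depend on $j$. Choose $h$ with $\|T_h(P_{g_0})-g_0\|_p\le\eta$. Since
$P_{\bar g}\to P_{g_0}$ weakly as $j\to\infty$, we can then choose $j$ with
$\|T_h(P_{\bar g})-g_0\|_p\le2\eta$. For all large $n$, the event
\[
\mathcal E=\big\{\|\widehat f_h-g_0\|_p\le3\eta,\quad
\|\widehat f_{H_n}-\bar g\|_p\le\eta\big\}
\]
has $P_{\bar g}$-probability at least $1-\eta$. Fix such an $n$.

Divide $[0,1]$ into intervals $[lt,(l+1)t]$ of length $t$. With independent copies
$U_l$ of $U$, define on the $l$-th interval
\[
g(y)=\bar g(y)+\alpha\,w(lt)\,\psi_{U_l}(y/t-l).
\]
Every realization is in $\mathcal G$, and $\E g=\bar g$. For small $t$, all
realizations satisfy
\[
\|g-\bar g\|_p\ge\mathfrak a\sigma-\eta,\qquad
\|g-g_0\|_p\le\mathfrak b\sigma+\eta .
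\]
By Lemma \ref{lem:collision}, for small $t$ some realization has
$P_g[\mathcal E]\ge1-2\eta$. On $\mathcal E$,
\begin{equation}\label{eq:stage1}
J_n(H_n)\ge(\mathfrak a-2\beta)\sigma,\qquad J_n(h)\le(\mathfrak b+4\beta)\sigma .
\end{equation}

\noindent\textbf{\textit{Gluing}}. Start from $g^{(0)}=1$. Obtain $g^{(j)}$ from
$g_0=g^{(j-1)}$ by one stage, with $\beta_j\to0$ and $n_j\to\infty$. Choose the
amplitudes so small that the increments have uniform norms summing to less than
$1/2$, and to at most $\eta_j/n_j$ after stage $j$. The limit $g$ is a continuous
density with values in $[1/2,3/2]$. Replacing $g^{(j)}$ by $g$ changes each loss,
and each probability at sample size $n_j$, by at most $\eta_j$. So
\eqref{eq:stage1} holds under $P_g$ with probability at least $1-3\eta_j$, with
$3\beta_j$ and $5\beta_j$ in place of $2\beta$ and $4\beta$. This proves (ii).
\qed

\subsection{Proof of Theorem \ref{thm:lower}}

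We first construct one stage. Let $0<M\le1/4$, and let $1/\beta\ge2$ be an integer.
Let $g_0$ have compact support and integral $1-M$, with $0\le g_0\le1$. Define
$M_1$, $a$, $b$ and $\eta$ by
\[
M_1+b=M,\qquad a=\beta M_1=\phi b,\qquad\eta=\beta b .
\]
The remaining mass $M$ will be placed on two intervals, $M_1$ on the first and $b$
on the second.

\medskip\noindent\textbf{\textit{Facts about the kernel}}. Choose an integer $A$
such that $K'=K\I(K\le A)\I_{[-A,A]^D}$ has mass at least $1-\eta$ and
$f_\bx[[-A,A]^d]\ge1-\eta$. Let $\nu_h$ be the $y$-marginal of $\widehat f_h$. For
every set $F\subset\R$, even one that depends on the data,
\begin{equation}\label{eq:set}
J_n(h)/2\ge g[F]-\nu_h[F].
\end{equation}
We use three facts.
\begin{enumerate}
\item[(P1)] Each observation places mass at most $\eta/n$ of $\nu_h$ at distance
more than $Ah$ from $y_i$.
\item[(P2)] There is $\delta$, with $1/\delta$ an integer, such that
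$\nu_h[F]\le2\eta$ whenever $F$ occupies at most a fraction $\delta$ of each
interval of a grid with mesh at most $h$. Indeed, the marginal of $K'$ is at most
$A(2A)^d$, so $\nu_h[F]\le\eta+A(2A)^d(2A+2)\delta$.
\item[(P3)] Let $S$ be a union of $V$ unit intervals, and let $\widehat f_h^S$ be
the part of $\widehat f_h$ due to observations with $y_i\in S$. If $Ah\le1$, then
\[
\E\|\widehat f^S_h-\E\widehat f_h^S\|\le4\eta+C_A\sqrt{V/(nh^D)} .
\]
Indeed, discarding $K-K'$ and the observations with $\bx_i\notin[-A,A]^d$ costs at
most $4\eta$. The rest lives on a set of volume at most $3V(2A+2)^d$, and its
integrated variance is at most $A/(nh^D)$. Now use the Cauchy--Schwarz inequality.
\end{enumerate}

\noindent\textbf{\textit{The two models}}. Fix an integer $N\ge(2A+1)/\eta$. Take
intervals $I_1$ and $I_2$ with integer endpoints, to the right of the support of
$g_0$, with the three sets at mutual distance at least one. Their lengths are
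$|I_1|=N/\delta$ and $|I_2|=\lceil\Lambda n\rceil$, with $\Lambda$ chosen below. Put
\[
\lambda_1=M_1/|I_1|,\qquad\lambda_2=b/|I_2|,\qquad
g^\flat=g_0+\lambda_1\I_{I_1}+\lambda_2\I_{I_2}.
\]

Divide $I_1$ into periods of length $Nh_\circ$, each made of $N$ intervals of
length $h_\circ$. Let $Z$ consist of the initial fraction $\delta$ of the
$(A+1)$-st interval of each period. The function $\pi=(N/\delta)\I_Z$ has mean one
on each period. The $Ah_\circ$-neighborhood $Z^+$ of $Z$ lies in $I_1$ and occupies
at most a fraction $\eta$ of it.

Next divide $I_1$ and $I_2$ into blocks of length $t$, where $t$ divides
$\delta h_\circ$. Split each block of $I_1$ into $1/\beta$ equal parts, and each
block of $I_2$ into $1/\delta$ equal parts. Select one part in each block,
uniformly and independently. Let $W_1\subset I_1$ and $W_2\subset I_2$ be the
unions of the selected parts. Define two random densities:
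\begin{align*}
\text{Model 0:}\quad g&=g_0+\lambda_1\{1+\I_{W_1}(\pi-1)\}\I_{I_1}
+\lambda_2\I_{I_2},\\
\text{Model 1:}\quad g&=g_0+\lambda_1\{1+\beta(\pi-1)\}\I_{I_1}
+(\lambda_2/\delta)\I_{W_2}.
\end{align*}
For large $n$, every realization is a density bounded by one. The two models have
the same mean $\bar g$. We identify a function of $y$ with its product with
$f_\bx$ when convolving with $K_h$.

With $\omega$ as in Lemma \ref{lem:average}, choose the parameters in this order.
\begin{enumerate}
\item $h_0\le1/A$ such that $\|K_{h_0}*g^\flat-g^\flat\|\le\eta$ for all
$|I_2|\ge1$.
\item $\Lambda$ such that $C_A\sqrt{2\Lambda/h_0^D}\le\eta$.
\item $h_\circ\le1/A$ such that $1/(Nh_\circ)$ is an integer,
$\omega(Nh_\circ/h_0)\le\eta$, and $2Ah_\circ\le\eta\Lambda$.
\item $h_1\le1/A$ such that $\|K_{h_1}*g'-g'\|\le\eta$, where
$g'=\bar g\,\I_{I_2^c}$. This function does not depend on $n$.
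\item $n$ large.
\item $t$ such that $n^2t\le\beta$ and $2\omega(n^2t)\le\eta$.
\end{enumerate}
The bounds below hold for every realization of $W_1$ and $W_2$. The lower bound
they require on $n$ does not depend on $t$.

\medskip\noindent\textbf{\textit{Good bandwidths}}. In Model 0, $g-g^\flat$ has
integral zero over each period, and $\|g-g^\flat\|\le2\beta M_1=2a$. Lemma
\ref{lem:average} gives $\|K_{h_0}*(g-g^\flat)\|\le2\eta$. By (P3) with
$V\le2\Lambda n$, it follows that $R_n(h_0)\le2a+C\eta$.

In Model 1, bound the contribution of $I_2$ to the risk by $2b$, and apply (P3) to
the rest, for which $V$ is fixed. This gives $R_n(h_1)\le2b+C\eta$. By Lemma
\ref{lem:mcd}, with probability tending to one,
\begin{equation}\label{eq:good}
J_n(h_0)/2\le\phi b+C\eta\ \text{ in Model 0},\qquad
J_n(h_1)/2\le b+C\eta\ \text{ in Model 1}.
\end{equation}

\noindent\textbf{\textit{Large bandwidths in Model 1}}. The set $F=Z\cup W_2$ has
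$g[F]\ge a+b$. It occupies at most a fraction $\delta$ of each grid interval of
length $h_\circ$. By \eqref{eq:set} and (P2), for every sample,
\begin{equation}\label{eq:large}
J_n(h)/2\ge a+b-2\eta=\phi^2b-2\eta\qquad\text{for all }h\ge h_\circ .
\end{equation}

\noindent\textbf{\textit{Small bandwidths in Model 0}}. Here $g[Z^+]\le a+\eta$ and
$g[I_1\setminus Z]\le(1-\beta)M_1$. With probability tending to one, the sample
frequencies of these two sets exceed their probabilities by at most $\eta$. Work on
this event, and first let $n^{-2}\le h<h_\circ$. Put $G=I_1\setminus Z^+$. By (P1),
\[
\nu_h[Z]\le a+3\eta,\qquad\nu_h[G]\le(1-\beta)M_1+2\eta .
\]
Both $Z$ and $G$ are unions of blocks, up to endpoints, and $\I_{W_1}-\beta$ has
mean zero on each block of $I_1$. So Lemma \ref{lem:average} gives
\[
\nu_h[Z\cap W_1]\le\beta a+C\eta,\qquad
\nu_h[G\setminus W_1]\le(1-\beta)^2M_1+C\eta .
\]
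On the other hand, $g[Z\cap W_1]=a$ and $g[G\setminus W_1]\ge(1-\beta)M_1-\eta$. On
each of these two sets, $g$ thus exceeds $\nu_h$ by at least $(1-\beta)a-C\eta$.

Let $F'$ be the set of points of $I_2$ at distance more than $Ah_\circ$ from every
$y_i$. Then $\nu_h[F']\le\eta$ and $g[F']\ge b(1-2Ah_\circ/\Lambda)\ge b-\eta$.
Apply \eqref{eq:set} to the union of the three disjoint sets. Since
$\beta a=\phi\eta$ and $2\phi+1=\phi^3$,
\begin{equation}\label{eq:small}
J_n(h)/2\ge2a+b-C\eta=\phi^3b-C\eta .
\end{equation}
If $h<n^{-2}$, take for $F$ the set of points at distance more than $An^{-2}$ from
every $y_i$. Then $J_n(h)/2\ge1-2A/n-\eta\ge\phi^3b$. So \eqref{eq:small} holds for
all $h<h_\circ$.

\medskip\noindent\textbf{\textit{The selector}}. Under $\bar g$, one of the events
$\{H_n<h_\circ\}$ and $\{H_n\ge h_\circ\}$ has probability at least $1/2$. Use
Model 0 in the first case and Model 1 in the second. By Lemma \ref{lem:collision},
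the event has probability at least $1/2-\beta$ under some realization $g$ of that
model. Combining \eqref{eq:good} with \eqref{eq:small} or \eqref{eq:large} gives
$\rho_n\ge\phi^2-C\beta$ with probability at least $1/2-2\beta$.

\medskip\noindent\textbf{\textit{Gluing}}. Start from $g^{(0)}=\I_{[0,1]}$. At stage
$j$, apply the construction to $g_0=g^{(j-1)}-M^{(j)}\I_{[0,1]}$, with
$\beta_j\to0$ and $n_j\to\infty$, and call the result $g^{(j)}$. Choose the masses
so that $\sum_jM^{(j)}\le1/4$ and $\sum_{i>j}M^{(i)}\le\eta_j/n_j$. Then $g^{(j)}$
converges in $L_1$ to a density $g\le1$, and $\|g-g^{(j)}\|\le2\eta_j/n_j$.
Replacing $g^{(j)}$ by $g$ changes each loss, and each probability at sample size
$n_j$, by at most $2\eta_j$. Hence $\rho_{n_j}\ge\phi^2-C\beta_j$ with probability
at least $1/2-C\beta_j$ under $g$. \qed

\subsection{Proof of Lemma \ref{lem:poisson}}

It suffices to find uniformly Lipschitz functions $\psi_x$ with $\psi_x(0)=0$ and
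\begin{equation}\label{eq:two}
|\E\psi_x(N)-(\lambda-x)_+|\le\delta v(\lambda),\qquad\delta=\tau/3 .
\end{equation}
By Lemma \ref{lem:sqrt}, $\psi_x(j)-2\delta\sqrt j$ then has the required
properties.

\medskip\noindent\textbf{\textit{Large $x$}}. Let $Z$ be standard normal. The
functions $t\mapsto\E\chi(t+Z)$, with $\chi\in C_c^\infty(\R)$, are dense in
$C_0(\R)$. This is because a finite signed measure that annihilates them has zero
Fourier transform. Since $t_+-\E(t+Z)_+$ belongs to $C_0(\R)$, there is a Lipschitz
function $G$ such that $G(t)=t_+$ for $|t|\ge B$, for some $B$, and
$\sup_t|\E G(t+Z)-t_+|\le\delta/2$. Put
\[
\psi_x(j)=\sqrt x\,G\big((j-x)/\sqrt x\big).
\]
It has the Lipschitz constant of $G$, and $\psi_x(0)=0$ when $x\ge B^2$.

As $x\to\infty$, the Wasserstein-$1$ distance between $(N-\lambda)/\sqrt x$ and $Z$
tends to zero uniformly over $|\lambda-x|\le x^{2/3}$. This gives \eqref{eq:two}
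for those $\lambda$ when $x$ is large.

If $|\lambda-x|>x^{2/3}$, let $\mathcal L$ be the affine function that agrees with
$(\cdot-x)_+$ near $\lambda$. For large $x$, the Lipschitz function
$\psi_x-\mathcal L$ vanishes within distance $|\lambda-x|/2$ of $\lambda$. So the
left side of \eqref{eq:two} is at most
\[
C_G\,\E\frac{(N-\lambda)^2}{|\lambda-x|}=\frac{C_G\lambda}{|\lambda-x|}
\le C_G\,v(\lambda)\frac{\sqrt x+\sqrt{|\lambda-x|}}{|\lambda-x|}
\le2C_G\,x^{-1/6}v(\lambda).
\]
Thus \eqref{eq:two} holds for all $x\ge x_0$, for some $x_0$.

\medskip\noindent\textbf{\textit{Bounded $x$}}. For $x,x'\ge\tau$ we have
$|(\lambda-x)_+-(\lambda-x')_+|\le|x-x'|v(\lambda)/v(\tau)$. It therefore suffices
to treat finitely many $x\in[\tau,x_0]$, with $\delta/2$ in place of $\delta$.

The functions $\lambda\mapsto\Prob[N=j]/v(\lambda)$, $j\ge1$, extended continuously
to zero, span a dense subspace of $C_0[0,\infty)$. Indeed, suppose a finite signed
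measure $\nu$ annihilates them. Then the Laplace transform of
$\max(1,\sqrt\lambda)\,\nu(d\lambda)$ and all its derivatives vanish at $1$, so
$\nu=0$. The function $\min(\lambda,x)/v(\lambda)$ lies in $C_0[0,\infty)$. Hence
there is a finitely supported $\chi$ with $\chi(0)=0$ and
$|\E\chi(N)-\min(\lambda,x)|\le\delta v(\lambda)/2$. Take $\psi_x(j)=j-\chi(j)$.
\qed

\subsection{Proof of Lemma \ref{lem:compare}}\label{app:compare}

Write $R=R_n$, $J'(h)=\|u_h-f\|$ and $R'(h)=\E J'(h)$. The constant in $\zeta$ may
increase from line to line.

\medskip\noindent\textbf{\textit{Two identities}}. For $k\le h$ and
$\theta=k^2/h^2$, characteristic functions give
\begin{equation}\label{eq:res}
K_h=\theta K_k+(1-\theta)K_k*K_h .
\end{equation}
Similarly, for $h_*\le h<k$,
\begin{equation}\label{eq:mono}
K_h-K_k=\frac{k^2-h^2}{k^2-h_*^2}\ \nu*(K_{h_*}-K_k).
\end{equation}
Here $\nu$ is the probability measure that puts mass $h_*^2/h^2$ at zero and
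spreads the rest according to $K_h$.

\medskip\noindent\textbf{\textit{The noise level}}. Let $Q$ range over the grid
cubes of side $k$, and put $s(k)=n^{-1}\sum_Qv(nf[Q])$. We claim that
\begin{equation}\label{eq:noise}
s(k)\le C\{R(k)+n^{-1/2}\}.
\end{equation}
Fix $\bz\in Q$, and let $\xi_i=K_k(\bz-\bz_i)\ge C^{-1}k^{-D}\I(\bz_i\in Q)$. For
any integrable $Y$ and constant $c$, $\E|Y-c|\ge\E|Y-\E Y|/2$. With independent
random signs $e_i$, Lemmas \ref{lem:khin} and \ref{lem:sqrt} give
\[
4n\,\E|\widehat f_k(\bz)-f(\bz)|\ge\E\Big|\sum_ie_i\xi_i\Big|-\sqrt n\,\E\xi_1
\ge C^{-1}k^{-D}v(nf[Q])-\sqrt n\,\E\xi_1 .
\]
Integrating over $\bz$ proves \eqref{eq:noise}.

\medskip\noindent\textbf{\textit{Sample splitting}}. Let
$\Sigma_j=\E\|\sum_{i\le j}\{K_h(\cdot-\bz_i)-K_h*f\}\|$. This is nondecreasing in
$j$, and $\Sigma_n\le2nR(h)$. Apply Lemma \ref{lem:khin} pointwise to
$\lfloor n/m\rfloor$ blocks of $m$ terms. By convexity of the Euclidean norm, this
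gives $\Sigma_m\le C\eps\Sigma_n$. Therefore
\begin{equation}\label{eq:split}
|R'(h)-R(h)|\le\E\|\widehat f_h-u_h\|
\le\frac{\Sigma_m}n+\frac{m\Sigma_{n-m}}{n(n-m)}\le C\eps R(h).
\end{equation}

\noindent\textbf{\textit{Light and heavy cells}}. Fix $k$. Choose an integer
$A=A_\eps$ such that $K$ has mass at most $\eps$ outside $[-A,A]^D$, and put
$\beta=\eps(2A+1)^{-D}$. Call a cube $\Delta$ of side $\eps k$ \emph{light} if
$f[\Delta]\le\beta\eps^D/n$, and \emph{heavy} otherwise. Split $f=f^L+f^H$ and
$u_k=u_k^L+u_k^H$ accordingly, the latter by the cells that contain the
observations. We claim that every density $u$ satisfies
\begin{equation}\label{eq:key}
\|K_k*u-f\|\le R'(k)+2\sum_{\Delta\text{ heavy}}(f[\Delta]-u[\Delta])_+
+C\eps\{\|u-f\|+s(k)\}.
\end{equation}

Let $e$ be the restriction of $f-u$ to the heavy cells. Since $u\ge0$,
\[
\tfrac12\|K_k*u-f\|=\int(f-K_k*u)_+\le\int(f-K_k*f^H)_++\int(K_k*e)_+ .
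\]
By Lemma \ref{lem:average}, and because $\nabla K$ is integrable, the last term is
at most $\sum_{\text{heavy}}(f[\Delta]-u[\Delta])_++C\eps\|u-f\|$. By Jensen's
inequality, the first term is at most
\[
\E\int(f-u_k^H)_+\le\tfrac12R'(k)+\E\int\min(f,u_k^L).
\]
The function $t\mapsto\min(f(\bz),t)$ is subadditive, so
\begin{align*}
\E\int\min(f,u_k^L)
&\le\int f^L(\bz)\int\min\{nf(\bz'),K_k(\bz'-\bz)\}\,d\bz'\,d\bz\\
&\le\sum_Qf^L[Q]\Big\{\eps+\sum_{Q'\sim Q}\min(1,nf[Q'])\Big\}.
\end{align*}
Here $Q'\sim Q$ ranges over the $(2A+1)^D$ cubes within $A$ steps of $Q$ in each
coordinate. Now $f^L[Q]\le\min(f[Q],\beta/n)$ and $\min(1,\lambda)\le v(\lambda)$.
So the right side is at most $\{\eps+\beta(2A+1)^D\}s(k)=2\eps s(k)$. This proves
\eqref{eq:key}.

\medskip\noindent\textbf{\textit{The validation statistics}}. Let $\E'$ denote
expectation given the observations that define $u_h$. Clearly
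$\E'\mathsf T(h,k)\le J'(h)$. In $\mathsf L$, replacing $\min(N,m)$ by $N$, with
extra independent observations, changes the mean by at most $2L_\tau/\sqrt\mu$.
After this change, $N_\Delta$ is Poisson with mean $\mu f[\Delta]$. Lemma
\ref{lem:poisson} then gives
\[
\E'\mathsf L(h,k)\le2\sum_\Delta(f[\Delta]-u_h[\Delta])_++\frac{2L_\tau}{\sqrt\mu}
\le J'(h)+\frac{2L_\tau}{\sqrt\mu}.
\]
For a lower bound, note that $x_\Delta\le\mu u_h[\Delta]+\tau$, and that
$v(\mu f[\Delta])\ge\beta\eps^{D+2}/2$ for heavy $\Delta$. Hence
\[
\E'\mathsf L(h,k)\ge2\sum_{\Delta\text{ heavy}}(f[\Delta]-u_h[\Delta])_+
-2\tau\Big(1+\frac2{\beta\eps^{D+2}}\Big)\frac1\mu\sum_\Delta v(\mu f[\Delta])
-\frac{2L_\tau}{\sqrt\mu}.
\]
Each $Q$ contains $\eps^{-D}$ cubes $\Delta$, and $n/\mu\le2\eps^{-2}$. By the
Cauchy--Schwarz inequality,
$\mu^{-1}\sum_\Delta v(\mu f[\Delta])\le2\eps^{-1-D/2}s(k)$. We fix $\tau$,
depending only on $\eps$ and $D$, so small that the middle term above is at most
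$\eps s(k)$ in absolute value.

\medskip\noindent\textbf{\textit{Conclusion}}. Changing one observation changes
$J_n(h)$ and $J'(h)$ by at most $4/n$. Changing one validation observation changes
$\mathsf T$ by at most $2/m$, and $\mathsf L$ by at most $4L_\tau/\mu$. Also
$|\cH|\le Cn\log n$. By Lemma \ref{lem:mcd} and a union bound, with probability at
least $1-n^{-2}$, all these variables are within $\zeta$ of their means
(conditional means for $\mathsf T$ and $\mathsf L$). Together with
\eqref{eq:split}, this proves (i).

For $k\le h$, \eqref{eq:res} gives
$J'(h)\le\theta J'(k)+(1-\theta)\|K_k*u_h-f\|$. Apply \eqref{eq:key} with $u=u_h$,
the lower bound on $\E'\mathsf L(h,k)$, and \eqref{eq:noise}. We obtain
\[
J'(h)\le R'(k)+\ell(h)+C\eps\{J'(h)+R(k)\}+\zeta ,
\]
and (ii) follows from \eqref{eq:split}. For $h_*\le h<k$, \eqref{eq:mono} gives
\[
J'(h)-J'(k)\le\|u_h-u_k\|\le\|u_{h_*}-u_k\|
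=\mathsf T(h_*,k)+\mathsf T(k,h_*)\le\ell(h_*)+\ell(k),
\]
and (iii) follows in the same way. \qed

\subsection{Proof of Theorem \ref{thm:upper}}\label{app:upper}

Let $k$ minimize $R_n$ over $\cH$, and write $\widehat h=\widehat h(\gamma)$, so
that $\widehat h\ge h_*$. Put $r=\gamma\ell(h_*)$ if $k\le\widehat h$, and
$r=\ell(k)+\ell(h_*)$ otherwise. On the event of Lemma \ref{lem:compare}, for all
$\gamma\geq1$,
\begin{equation}\label{eq:regret}
J_n(\widehat h)\le(1+C\eps)\{R_n(k)+r\}+2\zeta,\qquad
\ell(k)\le(1+C\eps)R_n(k)+\zeta .
\end{equation}
Let $\gamma=\phi$. If $k\le\widehat h$, then $r\le\phi\ell(k)$. If $k>\widehat h$,
then $\ell(k)>\phi\ell(h_*)$, so $r\le(1+1/\phi)\ell(k)=\phi\ell(k)$. Since
$1+\phi=\phi^2$, this proves \eqref{eq:oracle}.

Choose $\eps_n\to0$ so slowly that $n\ge\eps_n^{-2}$ and
$C_{\eps_n}\le\sqrt{\log n}$ for large $n$. Fix $f$. We show that the additive
term is negligible and that bandwidths outside $\cH$ do not help.

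Take $\xi\ne0$ at which the characteristic function of $f$ is nonzero. Evaluating
Fourier transforms at $\xi$ gives $R_n(h)\ge\|K_h*f-f\|\ge c_f\min(1,h^2)$ for some
$c_f>0$. By concavity of $v$,
\[
s(h)\ge\int\min\big\{f,\sqrt{f/(nh^D)}\big\}\ge c_f\min\{1,(nh^D)^{-1/2}\}.
\]
Use the first bound for $h\ge n^{-1/(D+4)}$, and the second with \eqref{eq:noise}
for smaller $h$. For large $n$ we get $R_n(k)\ge c_f'n^{-2/(D+4)}$. Thus
$\log(n)/\sqrt n=o(R_n(k))$.

By \eqref{eq:res}, each $h\in[n^{-2},n]$ has a neighbor $h'\in\cH$ with
$\|K_h-K_{h'}\|\le4/n$, and hence $|J_n(h)-J_n(h')|\le4/n$. If $h<n^{-2}$, then
$\widehat f_h$ has mass $1-o(1)$ within distance $n^{-3/2}$ of the sample, on a set
of volume $o(1)$. If $h>n$, it has mass $o(1)$ on any fixed compact set. In both
cases $J_n(h)\ge2-o(1)$, uniformly in $h$ and in the sample. Since $R_n(k)\le2$,
\begin{equation}\label{eq:inf}
\inf_{h>0}R_n(h)\ge(1-o(1))R_n(k),\qquad
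\inf_{h>0}J_n(h)\ge(1-o(1))R_n(k),
\end{equation}
the second on the event of Lemma \ref{lem:compare}. The Borel--Cantelli lemma
finishes the proof. \qed

\subsection{Proofs of Theorems \ref{thm:lp} and \ref{thm:risk}}

\begin{proof}[Proof of Theorem \ref{thm:lp}]
The two least squares problems give
$T_h(\mu)=h^{-1}\mathbf e_1^\top\mathbf S_y^{-1}\mathbf R_{y,\bx}
\mathbf S_\bx^{-1}\mathbf e_0$, as in equation (2) of \cite{CCJM}. The entries of
the design matrices $\mathbf S_y$ and $\mathbf S_\bx$ are integrals of continuous
functions with respect to $\mu$. Those of $\mathbf R_{y,\bx}$ are integrals with
respect to $\mu\otimes\mu$ of bounded functions that are continuous off
$\{y_i=y_j\}$, a null set under $P_g\otimes P_g$. For fixed $h$, all integrands are
uniformly Lipschitz in $(y,\bx)$. So weak convergence to $P_g$ implies uniform
convergence of the three matrices on the cube.

Under $P_g$, the smallest eigenvalues of $\mathbf S_y$ and $\mathbf S_\bx$ are
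bounded away from zero, uniformly over the cube and over $h\le1/2$. This is because
$g\ge1/2$ and half of each one-dimensional window lies in $[0,1]$. This proves part
(ii) of Assumption \ref{as:smoother}. For part (i), the first step reproduces the
distribution function of $g$ exactly, since it does not depend on $\bx$. A Taylor
expansion shows that the slope in the second step is $g(y)+O(h)$, uniformly. Now
apply Theorem \ref{thm:p}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:risk}]
All losses are at most $1+\|K\|$. In case (i) of Theorem \ref{thm:p}, the
denominator tends to zero and the numerator does not. Otherwise, use the density
built in Appendix \ref{app:p}. At stage $j$, the exceptional probability is at most
$3\eta_j=3\beta_j\sigma_j$. Hence
\[
\E J_{n_j}(H_{n_j})\ge(1-3\eta_j)(\mathfrak a_j-3\beta_j)\sigma_j,\qquad
\inf_hR_{n_j}(h)\le(\mathfrak b_j+C_K\beta_j)\sigma_j .
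\]
The lower limit of the ratio is at least $\kappa_1=2$.

For the upper bound, we show that the average of $r$ over $\gamma$ is at most
$3\ell(k)/2$. If $\ell(h_*)=0$, then $r\le\ell(k)$. Otherwise write
$\ell(k)=x\ell(h_*)$ with $x\ge1$. If $\gamma\ge x$, then $k\le\widehat h$ and
$r=\gamma\ell(h_*)$. If $\gamma<x$, then $r\le(x+1)\ell(h_*)$. For $x\ge2$, this
gives $r\le3\ell(k)/2$. For $1\le x\le2$, the average of $r/\ell(h_*)$ is at most
\[
\int_x^2\gamma\,d\gamma+(x-1)(x+1)=1+\frac{x^2}2\le\frac{3x}2 .
\]
Take expectations in \eqref{eq:regret}, bound the loss by $2$ outside the event of
Lemma \ref{lem:compare}, and use \eqref{eq:inf}.
\end{proof}

\subsection{Technical lemmas}

\begin{lemma}[Hidden structure]\label{lem:collision}
Let $g$ be a random density on $\R$ with mean $\bar g$. Suppose its restrictions to
the intervals of a grid of mesh $t$ are independent. Then the law of a sample of
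size $n$ from $g$, averaged over $g$, is within total variation distance
$n^2t\|\bar g\|_\infty$ of the law of a sample from $\bar g$.
\end{lemma}

\begin{proof}
The two joint densities agree when no two observations share an interval. Under
$\bar g$, the complementary event has probability at most $n^2t\|\bar g\|_\infty$.
\end{proof}

Adjoining independent covariates or random seeds does not change this distance.

\begin{lemma}[Averaging]\label{lem:average}
Let $\omega(r)=\sup_{|\mathbf a|_\infty\le r}\|K(\cdot-\mathbf a)-K\|$, which tends
to zero with $r$. Let $\bar e$ be obtained from $e\in L_1$ by averaging over the
cells of a grid of mesh $r$, in some or all coordinates. Then
$\|K_h*(e-\bar e)\|\le\omega(r/h)\|e\|$. If $\chi:\R\to[-1,1]$ has mean zero on each
interval of a grid of mesh $r$, then
$|\int\chi(y)K_h(\bz-\bz')\,d\bz|\le2\omega(r/h)$ for all $\bz'$.
\end{lemma}

\begin{proof}
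Averaging moves each unit of mass by at most $r$, which gives the first bound. For
the second, subtract from $K_h(\cdot-\bz')$ its cell average in $y$. This leaves
the integral unchanged, and the difference has $L_1$ norm at most
$r^{-1}\int_{-r}^r\omega(r/h)\,da$.
\end{proof}

\begin{lemma}[Square roots of counts]\label{lem:sqrt}
If $N$ is Poisson or binomial with mean $\lambda$, then
$v(\lambda)/\sqrt2\le\E\sqrt N\le v(\lambda)$.
\end{lemma}

\begin{proof}
The upper bound follows from $\sqrt N\le N$ and Jensen's inequality. H\"older's
inequality gives
$\E\sqrt N\ge(\E N)^{3/2}(\E N^2)^{-1/2}\ge\lambda/\sqrt{1+\lambda}$.
\end{proof}

\begin{lemma}[Bounded differences \cite{McD}]\label{lem:mcd}
Let $W$ be a function of $m$ independent variables that changes by at most $c$ when
one of them changes. Then $\Prob[|W-\E W|>t]\le2\exp\{-2t^2/(mc^2)\}$.
\end{lemma}

\begin{lemma}[Symmetrization and Khintchine's inequality \cite{Sza}]
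\label{lem:khin}
Let $e_i$ be independent random signs. For independent centered variables $S_i$,
independent of the signs, $\E|\sum_iS_i|\ge\frac12\E|\sum_ie_iS_i|$. For real
numbers $a_i$, $\E|\sum_ie_ia_i|\ge(\frac12\sum_ia_i^2)^{1/2}$.
\end{lemma}

\end{document}
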